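\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts,cite}

\newtheorem{theo}{Theorem}[section]
\newtheorem{ques}[theo]{Question}
\newtheorem{lem}[theo]{Lemma}

\def\qed{\hfill \rule{4pt}{7pt}}
\def\pf{\noindent {\it Proof. }}

\begin{document}

\title{Graphs with no subdivision of $K_5$ are 5-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Haj\'os conjectured that graphs with no subdivision of $K_5$ are 4-colorable, and a theorem of Mader from 1998 implies that they are 6-colorable. We prove that they are 5-colorable, and in fact 5-choosable. For list coloring this is best possible. We also prove Mader's conjecture that every graph of minimum degree at least 5 contains $K_4^-$ or a subdivision of $K_5$. Together with a theorem of Ma and Yu, this gives a short proof of the Kelmans-Seymour conjecture. Both results follow from a structure theorem that requires no connectivity: every graph with no subdivision of $K_5$ has a planar part that is only lightly attached to the rest of the graph.

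\bigskip
AMS Subject Classification: 05C10, 05C15, 05C40, 05C83

Keywords: $K_5$-subdivision, Haj\'os' conjecture, list coloring, independent paths, planar graph.
\end{abstract}

\section{Introduction}

We write $TG$ for a subdivision of a graph $G$, and call the vertices of $TG$ that come from $G$ its {\it branch} vertices. The graph $K_4$ with one edge removed is denoted by $K_4^-$.

Planar graphs contain no $TK_5$. A conjecture of Haj\'os (see \cite{Th05}) asserts that this property alone accounts for the Four Color Theorem: every graph with no $TK_5$ is 4-colorable. The corresponding statement for $TK_{k+1}$ and $k$ colors is true for $k\le 3$ \cite{Di52}, false for $k\ge 6$ \cite{Ca79}, and open for $k=4,5$.

Mader \cite{Ma98} proved Dirac's conjecture that a graph with $n\ge 3$ vertices and no $TK_5$ has at most $3n-6$ edges. Such graphs are therefore 6-colorable, and we know of no better bound in the literature. The usual proofs of the Five Color Theorem do not carry over, since Kempe chains may cross and identifying two vertices may create a $TK_5$. He, Wang and Yu \cite{HWY} proved the Kelmans-Seymour conjecture that every 5-connected nonplanar graph contains $TK_5$. However, a minimal counterexample to Haj\'os' conjecture is only known to be 4-connected \cite{YZ06}; its 4-cuts are studied in \cite{SY16,XXYY}. Recently, Gir\~ao {\it et al.} \cite{D4CT} showed that every 5-chromatic graph contains a subdivision of $K_5$ or of the graph obtained from $K_5$ by splitting one vertex into two adjacent vertices of degree 3.

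We come within one color of Haj\'os' conjecture, and we solve the corresponding problem for list coloring. A graph is {\it $k$-choosable} if, whenever each vertex is given a list of $k$ colors, the graph has a proper coloring from these lists.

\begin{theo}\label{choose}
Every graph with no $TK_5$ is $5$-choosable.
\end{theo}

The bound is sharp, as Voigt \cite{Vo93} found planar graphs that are not 4-choosable. Theorem~\ref{choose} extends the theorems of Thomassen \cite{Th94} for planar graphs and of \v{S}krekovski \cite{Sk98} for graphs with no $K_5$ minor (see also \cite{WL10}).

Our second result was conjectured by Mader \cite{Ma98}; see also Section 7 of part IV of \cite{HWY}.

\begin{theo}\label{mader}
Every graph of minimum degree at least $5$ contains $K_4^-$ or $TK_5$.
\end{theo}

Ma and Yu \cite{MY10,MY13} proved that a 5-connected nonplanar graph containing $K_4^-$ contains $TK_5$. The four papers \cite{HWY} settle the remaining case of the Kelmans-Seymour conjecture, that of 5-connected graphs with no $K_4^-$. Theorem~\ref{mader} covers this case with no assumption on connectivity, and its proof uses no result from \cite{HWY,MY10,MY13,Ma98}.

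Both theorems come from one structural statement. Let $Y$ and $R$ be disjoint sets of vertices of a graph $G$, with $Y\ne\emptyset$ and $|R|\le 2$. Let $G\langle Y,R\rangle$ be obtained from $G[Y\cup R]$ by making $R$ a clique. We call $(Y,R)$ a {\it patch} of $G$ if
\begin{itemize}
\item[(a)] each vertex of $Y$ has at most two neighbors outside $Y\cup R$, and
\item[(b)] $G\langle Y,R\rangle$ has a plane drawing whose outer face is incident with the vertices of $R$, with the edge joining them (if $|R|=2$), and with every vertex of $Y$ that has a neighbor outside $Y\cup R$.
\end{itemize}
For example, a vertex $y$ of degree at most 4 gives a patch with $Y=\{y\}$. The definition is modeled on the induction hypothesis in \cite{Th94}.

\begin{theo}\label{main}
Every nonempty graph with no $TK_5$ has a patch.
\end{theo}

Here is an outline of the proof of Theorem~\ref{main}. As in \cite{HWY}, we grow a connected set $M$ for as long as a form of nonplanarity survives outside it; for us this is a $TK_4$ that can be reached from $M$ near each of its branch vertices. The difficulty is to find a single vertex of $M$ that can serve as the fifth branch vertex. In \cite{HWY} this is done by keeping $G/M$ 5-connected. We control instead the order in which $M$ grows: a vertex with two neighbors in $M$ always takes priority over a vertex with only one. Then any four neighbors of $M$, three of which have two neighbors in $M$, are joined by independent paths to one vertex of $M$. When $M$ can grow no further, we find either a patch or a $TK_4$ whose branch vertices meet this condition.

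The priority rule is a truncated form of the orderings of Mader \cite{Ma73} and of Nagamochi and Ibaraki \cite{NI92}. Diwan \cite{Di22} used Mader's method to find subdivisions of maximal 3-degenerate graphs, and the two lemmas of Section 3 are close relatives of his unavoidable configurations.

Section 2 lists the results that we quote. Section 3 treats the priority rule, and Section 4 relates patches to subdivisions of $K_4$. Section 5 contains the main argument, for 4-connected graphs. The three theorems are derived in Section 6, and Section 7 discusses what remains open.

\medskip

We fix some notation. Graphs are finite and simple. For $Y\subseteq V(G)$, let $N_G(Y)$ be the set of vertices outside $Y$ that have a neighbor in $Y$; we omit the subscript when the graph is $G$. A set $Y$ is {\it connected} if $G[Y]$ is, and we often identify a component with its vertex set. A path may consist of one vertex. Paths with a common end are {\it independent} if they share no other vertex. A {\it claw} on $a,b,c$ is a subdivision of $K_{1,3}$ with leaves $a,b,c$, and its vertex of degree 3 is its {\it center}. If a connected set $U$ has $a,b,c\in N(U)$, then there is a claw on $a,b,c$ with all other vertices in $U$. Vertices of a plane graph are {\it cofacial} if one face is incident with all of them.

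\section{Previous results}

We need four known results. The first is a standard consequence of Wagner's theorem \cite{Wa37}. Here $V_8$ is the cubic graph obtained from an 8-cycle by joining opposite vertices.

\begin{lem}\label{wagner}
Let $H$ be a $3$-connected graph with no $K_5$ minor. Then $H$ is planar, or $H\cong V_8$, or some three vertices of $H$ leave at least three components when deleted. In particular, a $4$-connected graph with no $K_5$ minor is planar.
\end{lem}

For completeness we recall the derivation. Add edges to $H$ to obtain an edge-maximal graph $H^+$ with no $K_5$ minor. By Wagner's theorem, $H^+$ is built from plane triangulations and copies of $V_8$ by pasting along triangles and edges. Since $H$ is 3-connected, either $H=H^+\cong V_8$, or $H^+$ is built from triangulations by pasting along triangles. In the latter case, suppose no triangle of $H^+$ leaves three components when deleted. Then, by induction, each pasting is along a triangle that bounds a face in both parts, so $H^+$ is planar.

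The second result is due to Whitney \cite{Wh32}, together with a standard fact about faces.

\begin{lem}\label{whitney}
Let $K$ be a subdivision of a $3$-connected planar graph. All plane drawings of $K$ have the same facial cycles. If two distinct facial cycles meet, then they meet in one vertex or in a path whose internal vertices have degree $2$ in $K$.
\end{lem}

The third is due to Wood and Linusson \cite{WL10}, who state it in terms of rooted $K_3$ minors.

\begin{lem}\label{triangle}
Let $a,b,c$ be distinct vertices of a graph $J$. Then $J$ contains a cycle and three disjoint paths from $a,b,c$ to that cycle, or there is a vertex $v$ such that each component of $J-v$ contains at most one of $a,b,c$.
\end{lem}

The last is the theorem of Thomassen \cite{Th94}.

\begin{lem}\label{thomassen}
Let $D$ be a plane graph, and let $R$ be empty, or consist of one vertex of the outer face, or consist of the ends of an edge of the outer face. Give each other vertex of the outer face a list of at least three colors, and each remaining vertex a list of at least five colors. Then every proper coloring of $R$ extends to a proper coloring of $D$ from these lists.
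\end{lem}

\section{Paths in admissible sets}

Let $G$ be a graph and $M\subseteq V(G)$. A vertex outside $M$ is {\it heavy for $M$} if it has at least two neighbors in $M$. Fix a clique $M_0$ of size 2 or 3. The {\it admissible} sets are defined recursively as follows. The set $M_0$ is admissible. If $M'$ is admissible and $v\in N(M')$, then $M'\cup\{v\}$ is admissible provided that
$$\mbox{$v$ is heavy for $M'$, or no vertex is heavy for $M'$.}$$
Admissible sets are connected.

\begin{lem}\label{link}
Let $M$ be admissible. Let $a_1,a_2,b_1,b_2\in N(M)$, not necessarily distinct, with $a_1$ and $b_1$ heavy for $M$. Then $G[M]$ has two disjoint paths that start at neighbors of $a_1$ and $a_2$, respectively, and end at neighbors of $b_1$ and $b_2$ in some order.
\end{lem}

\pf We use induction on $|M|$. If $M=M_0$, then $a_1,a_2$ have distinct neighbors in $M$, and so do $b_1,b_2$. The paths exist because $M$ is a clique.

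Let $M=M'\cup\{v\}$ as in the definition. If $v$ is adjacent to none of the four vertices, apply induction to $M'$. So by symmetry assume that $v$ is adjacent to $a_1$ or $a_2$. Put $(a,a')=(a_2,a_1)$ if $v$ is adjacent to $a_2$, and $(a,a')=(a_1,a_2)$ otherwise. Then $a$ is adjacent to $v$, and $a'\in N(M')$.

If $v$ is also adjacent to $b_1$ or $b_2$, define $b,b'$ in the same way. Take $v$ as one path, and as the other take a path in $G[M']$ from a neighbor of $a'$ to a neighbor of $b'$.

Otherwise $b_1$ is heavy for $M'$, and hence so is $v$. Apply induction to $M'$ and $v,a',b_1,b_2$, and add $v$ to the path that starts at a neighbor of $v$. \qed

\medskip

The next lemma will supply the fifth branch vertex. The statement about $S$ is needed only to pass from 4-connected graphs to arbitrary graphs.

\begin{lem}\label{center}
Let $M$ be admissible, and let $S$ be a clique with $|S|\le 3$ and $M\cap S=M_0$. Let $y_1,y_2,y_3,y_4\in N(M)$ be distinct, with at least three of them heavy for $M$. Then there are four independent paths from some vertex of $M$ to $y_1,y_2,y_3,y_4$, with all other vertices in $M$, which together contain at most one edge of $G[S]$.
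\end{lem}

\pf We use induction on $|M|$. Suppose $M=M_0$. If $|M|=2$, then some vertex of $M$ is adjacent to all four $y_i$, and at most one $y_i$ lies in $S$. If $|M|=3$, then $M=S$ and at least seven edges join the $y_i$ to $M$. So some vertex of $M$ is adjacent to three of the $y_i$, and it reaches the fourth using at most one edge of $G[S]$.

Now let $M=M'\cup\{v\}$ as in the definition, and note that $v\notin S$. Let $v$ be adjacent to exactly $k$ of the $y_i$, say to $y_1,\ldots,y_k$. If $k=0$, apply induction to $M'$. If $k\in\{1,2\}$, then one of $y_{k+1},\ldots,y_4$ is heavy for $M'$, and therefore $v$ is heavy for $M'$. So when $k=1$ we can apply induction to $M'$ and $v,y_2,y_3,y_4$, and then add the edge $vy_1$.

When $k\ge 2$ we take $v$ as the common end and use the edges $vy_1,\ldots,vy_k$. For $k=2$, the other two paths come from Lemma~\ref{link}, applied to $M'$ with $a_1=a_2=v$ and $\{b_1,b_2\}=\{y_3,y_4\}$. For $k=3$, the fourth path exists because $M'$ is connected. Shorten the four paths so that each is induced. Any two edges of $G[S]$ share a vertex other than $v$. So if two such edges were used, they would be consecutive on one path, and that path would not be induced. \qed

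\section{Exposed subdivisions and patches}

We begin with a convenient way to verify condition (b).

\begin{lem}\label{apex}
Let $Y$ be a nonempty connected set in a graph $G$, and let $R\subseteq V(G)-Y$ with $|R|\le 2$. Let $H$ be obtained from $G\langle Y,R\rangle$ by adding a new vertex adjacent to the vertices of $R$ and to each vertex of $Y$ that has a neighbor outside $Y\cup R$. If $H$ is planar, then $(Y,R)$ satisfies {\rm (b)}.
\end{lem}

\pf Draw $H$ in the plane. If $|R|=2$, then the triangle formed by $R$ and the new vertex bounds a face, because $Y$ is connected. Delete the new vertex, and take the face that contained it as the outer face. \qed

\medskip

Let $G$ be a graph with a specified vertex $x$, and let $F$ be a $TK_4$ in $G-x$. The {\it star} of a branch vertex $b$ of $F$ consists of $b$ and the internal vertices of the three subdivided edges at $b$. A vertex $v$ of $F$ is {\it reachable} if $G$ has a path from $x$ to $v$ that meets $F$ only in $v$. We say that $F$ is {\it exposed} if each of its four stars contains a reachable vertex. Note that the paths may equally well start in any connected set that contains $x$ and is disjoint from $F$.

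\begin{lem}\label{minor}
A connected graph with a $K_5$ minor contains an exposed $TK_4$, whichever vertex is specified.
\end{lem}

\pf Partition the vertex set into five connected, pairwise adjacent sets $X_0,\ldots,X_4$, with the specified vertex $x$ in $X_0$. Choose one edge between each pair of $X_1,\ldots,X_4$. Within each $X_i$, $1\le i\le 4$, join some vertex $b_i$ to the ends of the three chosen edges at $X_i$ by independent paths. We obtain a $TK_4$, say $F$, such that $V(F)\cap X_i$ lies in the star of $b_i$. Follow a path from $x$ to $b_i$ within $X_0\cup X_i$. Its first vertex on $F$ is reachable and belongs to this star. \qed

\medskip

Let $M$ be a connected set containing $x$. A nonempty set $Y\subseteq V(G)-M$ is an {\it $M$-lobe} if $R:=N(Y)-M$ has the following properties:
\begin{itemize}
\item $|R|\le 2$, and each vertex of $R$ has a neighbor outside $Y\cup R$;
\item if $|R|=2$, then some component of $G-(M\cup Y\cup R)$ is adjacent to both vertices of $R$.
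\end{itemize}
If $G$ is 4-connected, then every nonempty set $U\subseteq V(G)-M$ with $|N(U)-M|\le 3$ has a neighbor in $M$. It follows that
\begin{equation}\tag{$*$}
\mbox{if $Y\cap M=\emptyset$ and $R=N(Y)-M$ has size at most 2, then $G-(Y\cup R)$ is connected.}
\end{equation}
Indeed, a component of $G-(Y\cup R)$ not containing $M$ would have all its neighbors in $R$.

\begin{lem}\label{lobe}
Let $G$ be $4$-connected, and let $M$ be a connected set containing $x$ such that $G-M$ contains no exposed $TK_4$. Let $Y$ be an $M$-lobe in which every vertex has at most two neighbors in $M$. Then $G$ has a patch $(Y',R')$ with $Y'\subseteq Y$.
\end{lem}

\pf We may assume that no proper subset of $Y$ is an $M$-lobe, and that every vertex of $Y$ has degree at least 5. Let $R=N(Y)-M$ and $T=G\langle Y,R\rangle$. Vertices of $Y$ have degree at least 3 in $T$, so $|V(T)|\ge 4$.

We claim that $T$ is 3-connected. Otherwise let $R_1$ be a minimum cut of $T$, so that $|R_1|\le 2$. As $R$ is a clique of $T$, some component $Y_1$ of $T-R_1$ is disjoint from $R$. Let $Y_2$ be another component. Then $Y_1$ is a proper subset of $Y$, and $N(Y_1)-M=R_1$. A vertex of $R_1-R$ has a neighbor in $Y_2$, and a vertex of $R_1\cap R$ has a neighbor outside $Y\cup R$. If $|R_1|=2$, then $T$ has a path joining the vertices of $R_1$ whose interior is nonempty and lies in $Y_2$. Should this path use an edge joining the vertices of $R$, reroute that edge through a component of $G-(M\cup Y\cup R)$. Thus $Y_1$ is an $M$-lobe, a contradiction.

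In particular, $Y$ is connected. Let $H$ be obtained from $T$ by adding a vertex $x^*$ adjacent to the vertices of $R\cup (Y\cap N(M))$. A cut of $H$ of size at most 3 cannot contain $x^*$, since $T$ is 3-connected. Nor can it avoid $x^*$, since a component not containing $x^*$ would then have at most three neighbors in $G$, none of them in $M$. So $H$ is 4-connected. If $H$ is planar, then $(Y,R)$ is a patch by Lemma~\ref{apex}.

Suppose $H$ is not planar. By Lemmas~\ref{wagner} and \ref{minor}, $T$ contains a $TK_4$, say $F$, that is exposed in $H$ with $x^*$ as the specified vertex. Choose induced paths $P_1,\ldots,P_4$ from $x^*$ to the four stars, each meeting $F$ only in its last vertex. These paths use no edge with both ends in $R$. Every neighbor of $x^*$ in $H$ has a neighbor in $G-(Y\cup R)$, which is connected by $(*)$. So if $F$ is a subgraph of $G$, then $F$ is exposed in $G$, a contradiction.

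Hence $R=\{s,t\}$ and $F$ uses the added edge $st$. Replace this edge by a path $Q$ through a component $U$ of $G-(M\cup Y\cup R)$, to obtain a $TK_4$ in $G-M$. Since $U$ has a neighbor in $M$, some internal vertex of $Q$ is reachable. If the second vertex of $P_i$ is in $Y$, then it has a neighbor in $M$, so the end of $P_i$ is reachable. Otherwise $P_i$ ends at $s$ or $t$, and the corresponding star contains all internal vertices of $Q$. So the new $TK_4$ is exposed, again a contradiction. \qed

\section{The 4-connected case}

This section is devoted to the following rooted form of Theorem~\ref{main}.

\begin{theo}\label{rooted}
Let $G$ be a $4$-connected graph, and let $S$ be a clique in $G$ of size $2$ or $3$. Then $G$ contains a $TK_5$ that uses at most one edge of $G[S]$, or $G$ has a patch $(Y,R)$ with $Y\cap S=\emptyset$.
\end{theo}

\pf Suppose that neither conclusion holds. Then every vertex outside $S$ has degree at least 5. Let $x,x'$ be distinct vertices of $S$, and take $x$ as the specified vertex. By Lemma~\ref{lobe},
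\begin{itemize}
\item[(1)] if $M'$ is a connected set containing $x$ and $G-M'$ contains no exposed $TK_4$, then every $M'$-lobe disjoint from $S$ has a vertex with at least three neighbors in $M'$.
\end{itemize}

The set $V(G)-S$ is an $\{x,x'\}$-lobe, so by (1), $G-\{x,x'\}$ contains an exposed $TK_4$. Let $M_0=S$ if $G-S$ contains an exposed $TK_4$, and let $M_0=\{x,x'\}$ otherwise. Let $M$ be a maximal admissible set such that
$$\mbox{$K:=G-M$ contains an exposed $TK_4$,}$$
and let $F$ be an exposed $TK_4$ in $K$. By the choice of $M_0$, we have $M\cap S=M_0$.

Let $B$ be the set of vertices that are heavy for $M$. Then $S\subseteq M\cup B$. Each vertex of $K-B$ has at most one neighbor in $M$, and so has degree at least 4 in $K$. Our aim is to contradict the following statement.
\begin{itemize}
\item[(2)] There is no $z\in N(M)$ such that $V(K)=B\cup\{z\}$.
\end{itemize}
Indeed, if there were, then Lemma~\ref{center} would apply to the branch vertices of $F$. The resulting four paths and $F$ form a $TK_5$. It uses at most one edge of $G[S]$, since $K$ contains at most one vertex of $S$.

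\begin{itemize}
\item[(3)] $B\ne\emptyset$, and every exposed $TK_4$ in $K$ contains all of $B$.
\end{itemize}
The second assertion follows from the maximality of $M$, because $M\cup\{w\}$ is admissible for every $w\in B$. Suppose $B=\emptyset$, and let $w\in N(M)$. Then $M':=M\cup\{w\}$ is admissible, so $G-M'$ contains no exposed $TK_4$. Now $V(G)-M'$ is an $M'$-lobe disjoint from $S$, and each of its vertices has at most two neighbors in $M'$. This contradicts (1).

\begin{itemize}
\item[(4)] Every nonempty set $Y\subseteq V(K)-B$ satisfies $|N_K(Y)|\ge 3$.
\end{itemize}
Suppose not, and choose $Y$ so that $R:=N_K(Y)$ is as small as possible. Each $v\in R$ has a neighbor outside $Y\cup R$ in $G$; otherwise $v\notin B$, and $Y\cup\{v\}$ would be a better choice. Let $w\in B$. Choose $R'\subseteq R-\{w\}$ with $|R'|\le 1$ and $|R-R'|\le 1$, and put $M'=V(G)-(Y\cup R')$. By $(*)$, $M'$ is connected. Since $M\cup\{w\}\subseteq M'$, (3) shows that $G-M'$ contains no exposed $TK_4$. But $Y$ is an $M'$-lobe disjoint from $S$, and each of its vertices has at most two neighbors in $M'$: one in $M$ and one in $R-R'$. This contradicts (1).

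\begin{itemize}
\item[(5)] $K$ is a subdivision of a 3-connected graph.
\end{itemize}
Let $R\subseteq V(K)$ with $|R|\le 2$. The branch vertices of $F$ outside $R$ all lie in one component of $K-R$. Let $Y$ be a nonempty union of other components. We show that $|R|=2$ and that $J:=K[Y\cup R]$ is a path between the vertices of $R$. This implies that $K$ is 2-connected, and that suppressing its vertices of degree 2 leaves a simple 3-connected graph.

By (4), $Y\cap B\ne\emptyset$. So by (3), $R$ consists of two vertices $s,t$, and $F$ contains an $s$-$t$ path $Q$ whose interior lies in $Y$ and includes $Y\cap B$. The path $Q$ is part of one subdivided edge of $F$, say that between the branch vertices $b_1$ and $b_2$, with $b_1,s,t,b_2$ in this order.

We claim that each $y\in Y\cap B$ separates $s$ from $t$ in $J$. Otherwise replace $Q$ in $F$ by an $s$-$t$ path in $J-y$, obtaining a new $TK_4$, say $F'$. Start at $y$, which has a neighbor in $M$, and follow $Q$ toward $s$. The first vertex of $F'$ that we meet is reachable and lies in the star of $b_1$. The star of $b_2$ is reached in the same way, going toward $t$. Each of the other two stars of $F$ is reached by a path that has only its first vertex in $M$ and only its last vertex in $F$. Such a path avoids $Y$, since it could leave $Y$ only through $s$ or $t$. So it serves for $F'$ as well. Thus $F'$ is exposed and avoids $y$, contrary to (3).

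A component of $K[Y-B]$ has all its neighbors in $K$ on $Q$. If it had three, then the middle one would belong to $Y\cap B$ and would not separate $s$ from $t$ in $J$. So $Y\subseteq B$ by (4). The claim now gives $J=Q$, and (5) follows.

\medskip

We will use the following property of subdivisions of 3-connected graphs. Let $|R|\le 2$, and let $Y$ be a nonempty union of components of $K-R$. If some vertex outside $Y\cup R$ has degree at least 3 in $K$, then $|R|=2$ and $K[Y\cup R]$ is a path between the vertices of $R$. In particular, $K-R$ has at most two components.

The next claim is the main step.
\begin{itemize}
\item[(6)] For each $w\in B$, $K$ has a plane drawing in which every vertex of $N(M)$ is cofacial with $w$.
\end{itemize}
Let $W$ consist of $w$ and all vertices joined to $w$ by a path in $K$ whose vertices other than $w$ all have degree 2 in $K$. Put $M'=M\cup W$ and $L=K-W$. Then $M'$ is connected, and by (3), $L=G-M'$ contains no exposed $TK_4$. By (5), $L$ is a subdivision of a graph obtained from a 3-connected graph by deleting a vertex or an edge. So $L$ is 2-connected. Also by (5), each vertex of $L$ has at most one neighbor in $W$.

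Let $H$ be obtained from $L$ by adding a vertex $x^*$ adjacent to the vertices of $N(M')$. Since $G$ is 4-connected, every cut of $H$ of size at most 3 contains $x^*$. Hence $H$ is 3-connected. By Lemma~\ref{minor}, $H$ has no $K_5$ minor. Moreover $H\not\cong V_8$, since the vertices of $L$ not adjacent to $x^*$ have degree at least 5.

Suppose $H$ is planar. We obtain $K$ from $H$ by renaming $x^*$ as $w$, deleting some edges at $w$, and subdividing the remaining edges at $w$ as needed. This gives the drawing required in (6).

So by Lemma~\ref{wagner}, we may assume that $L-\{s,t\}$ has at least three components for some vertices $s,t$. Let $D_1,D_2,D_3$ be three of them. Each is adjacent to both $s$ and $t$, and so is an $M'$-lobe. Vertices of $L-B$ lie outside $S$ and have at most two neighbors in $M'$. Hence each $D_i$ meets $B$, by (1). Since $K-\{s,t\}$ has at most two components, at most one $D_i$ has no neighbor in $W$.

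Let $U_i$ be the component of $K-\{s,t,w\}$ containing $D_i$. Each component of $K[W]-w$ has just one neighbor in $L$, so $U_1,U_2,U_3$ are distinct. Each $U_i$ meets $B$ and is adjacent to $s$ and $t$, and we may assume that $U_1$ and $U_2$ are adjacent to $w$. Observe that if a $TK_4$ in $K$ avoids some $U_k$, then each of $s,t,w$ that lies on it is reachable: $w$ directly from $M$, and $s,t$ through $U_k$. Let $J_i$ be the graph formed by the edges of $K$ with at least one end in $U_i$.

We claim that if $U_i$ is adjacent to $w$, then $J_i$ is a claw on $s,t,w$. Let $\{i,j,k\}=\{1,2,3\}$ with $U_j$ adjacent to $w$, and take a claw on $s,t,w$ in $J_j$. Suppose $J_i$ contains a cycle and three disjoint paths from $s,t,w$ to it. Together with the claw, these form a $TK_4$ that avoids $U_k$. The stars of its three branch vertices on the cycle contain $s,t,w$, respectively. The fourth star contains all vertices of the claw in $U_j$, and one of these is reachable because $U_j$ is connected and meets $B$. So this $TK_4$ is exposed, contrary to (3).

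By Lemma~\ref{triangle}, there is therefore a vertex $v$ such that each component of $J_i-v$ contains at most one of $s,t,w$. As $U_i$ is connected, $v\in U_i$. The center of the claw in $J_j$ has degree at least 3 in $K$. So the property stated after (5) shows that each component of $J_i-v$ forms, with $v$, a path from $v$ to one of $s,t,w$. This proves the claim.

Let $d_1,d_2$ be the centers of $J_1,J_2$. They have degree 3 in $K$, so they lie in $B$. Suppose two of $s,t,w$ are adjacent, or are joined by a path through a fourth component of $K-\{s,t,w\}$. This edge or path forms with $J_1\cup J_2$ a $TK_4$ whose branch vertices are $d_1,d_2$ and those two vertices. It avoids $U_3$, and all its branch vertices are reachable, contrary to (3). As $K$ is 2-connected, it follows that $K=J_1\cup J_2\cup J_3$. Finally, $J_3$ is a claw if $U_3$ is adjacent to $w$, and is an $s$-$t$ path otherwise. So $K$ has maximum degree 3, and $V(K)=B$. This contradicts (2), and completes the proof of (6).

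\medskip

Fix a plane drawing of $K$. By (3), (5), (6) and Lemma~\ref{whitney}, every vertex of $B$ is cofacial with every vertex of $N(M)$ in this drawing.

\begin{itemize}
\item[(7)] There exists $z\in N(M)$ such that no face of $K$ is incident with all vertices of $Z:=B\cup\{z\}$.
\end{itemize}
First, no face is incident with all of $N(M)$. Otherwise we could draw a new vertex in that face and join it to $N(M)$. This vertex lies in a face of $F$, and the boundary of that face misses one of the four stars. So $F$ would not be exposed.

Second, at most one face is incident with all of $B$. Otherwise, by Lemma~\ref{whitney}, $B$ lies on a path $P$ whose internal vertices have degree 2 in $K$. Then $V(K)-V(P)$ is nonempty and has at most two neighbors in $K$, contrary to (4).

If some face is incident with all of $B$, choose $z\in N(M)$ not incident with it. Otherwise choose any $z\in B$. This proves (7).

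\medskip

Any two vertices of $Z$ are cofacial. By (2), $K-Z$ has a component $Y$.

\begin{itemize}
\item[(8)] $N_K(Y)$ consists of exactly three vertices, and they are not cofacial.
\end{itemize}
Suppose three vertices $a,b,c\in N_K(Y)$ are incident with a face $f$. Take a claw on $a,b,c$ through $Y$, and draw a second claw on $a,b,c$ inside $f$. Their union $\Theta$ is a plane $TK_{2,3}$. By (7), some $u\in Z$ is not incident with $f$. Then $u$ lies in a face of $\Theta$, and this face is not incident with one of $a,b,c$, say $c$. But $u$ and $c$ are incident with a common face of $K$, which is different from $f$ and hence disjoint from $\Theta$. This is impossible. So no three vertices of $N_K(Y)$ are cofacial.

Now suppose $|N_K(Y)|\ge 4$. Contract a spanning tree of $K[Y]$ to a vertex $y$; this does not affect which vertices of $Z$ share a face. Let $ya,yb,yc,yd$ be edges to four distinct vertices of $Z$, in this cyclic order around $y$. A curve from $a$ to $c$ through a common face $f$, together with the path $ayc$, separates $b$ from $d$. So the face shared by $b$ and $d$ is also $f$, and $a,b,c$ are cofacial, a contradiction. With (4), this proves (8).

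\medskip

Let $N_K(Y)=\{a,b,c\}$, where $c\in B$. We show that $(Y,\{a,b\})$ is a patch. A vertex of $Y$ has at most one neighbor in $M$, and its only other possible neighbor outside $Y\cup\{a,b\}$ is $c$. So (a) holds.

Let $f$ be a face incident with $a$ and $b$. By (8), $f$ is not incident with $c$. Draw the edge $ab$ in $f$, unless it is already present. The vertex $c$ is cofacial with $a$, with $b$, and with every vertex of $Y\cap N(M)$, in each case through a face other than $f$. So we may add all missing edges from $c$ to these vertices without creating a crossing. By Lemma~\ref{apex}, with $c$ as the new vertex, (b) holds.

Thus $(Y,\{a,b\})$ is a patch. It satisfies $Y\cap S=\emptyset$, because $S\subseteq M\cup B$. This contradiction completes the proof. \qed

\section{Proofs of Theorems~\ref{choose}, \ref{mader} and \ref{main}}

\noindent{\it Proof of Theorem~\ref{main}.} Suppose $G$ is a nonempty graph with no $TK_5$ and no patch. Then $G$ has minimum degree at least 5. Call a nonempty set $X\subseteq V(G)$ {\it detachable} if $|N(X)|\le 3$ and any two vertices of $N(X)$ are joined by a path with no internal vertex in $X\cup N(X)$. The set $V(G)$ is detachable. Let $X$ be a minimal detachable set, and put $S=N(X)$.

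We have $|X\cup S|\ge 6$. Also $|S|\ge 2$; otherwise we could delete from $X$ a vertex adjacent to every vertex of $S$, and obtain a smaller detachable set. Let $G^*$ be obtained from $G[X\cup S]$ by making $S$ a clique.

We claim that $G^*$ is 4-connected. Otherwise let $S_1$ be a minimum cut of $G^*$, so that $|S_1|\le 3$. Some component $X_1$ of $G^*-S_1$ is disjoint from $S$; let $X_2$ be another component. Then $X_1$ is a proper subset of $X$, and $N(X_1)=S_1$. Given two vertices of $S_1$, take a shortest path between them in $G^*$ with all internal vertices in $X_2$. It is induced, so it uses at most one edge of $G^*[S]$. Replace that edge, if there is one, by a path of $G$ with no internal vertex in $X\cup S$. This shows that $X_1$ is detachable, a contradiction.

Apply Theorem~\ref{rooted} to $G^*$ and $S$. A patch $(Y,R)$ of $G^*$ with $Y\subseteq X$ is also a patch of $G$. So $G^*$ contains a $TK_5$ that uses at most one edge of $G^*[S]$. Replacing this edge as above gives a $TK_5$ in $G$, a contradiction. \qed

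\bigskip

\noindent{\it Proof of Theorem~\ref{choose}.} We use induction on the number of vertices. Let $G$ be a nonempty graph with no $TK_5$, with a list of five colors at each vertex. By Theorem~\ref{main}, $G$ has a patch $(Y,R)$. Color $G-Y$ by induction. From the list of each vertex of $Y$, remove the colors of its neighbors outside $Y\cup R$. In the drawing given by (b), the vertices of $Y$ on the outer face retain at least three colors, and the others retain five. If the coloring of $R$ is proper in $G\langle Y,R\rangle$, then it extends to $Y$ by Lemma~\ref{thomassen}.

Otherwise $R=\{s,t\}$, and $s$ and $t$ have the same color $\alpha$. Temporarily give $t$ a new color $\beta$, and replace $\alpha$ by $\beta$ in the lists of the neighbors of $t$ in $Y$. Lemma~\ref{thomassen} now applies. In the resulting coloring, no vertex of $Y$ receives $\beta$, and no neighbor of $t$ receives $\alpha$. So we may restore the color of $t$. \qed

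\bigskip

\noindent{\it Proof of Theorem~\ref{mader}.} Let $G$ have minimum degree at least 5 and no $TK_5$. By Theorem~\ref{main}, $G$ has a patch $(Y,R)$. Choose one with $|Y|$ minimum and, subject to this, with $|R|$ minimum. Let $D=G\langle Y,R\rangle$ be drawn as in (b). Each vertex of $Y$ has degree at least 3 in $D$, so $|V(D)|\ge 4$.

By minimality, $Y$ is connected and each vertex of $R$ has a neighbor in $Y$. Moreover $|R|=2$; otherwise we could move a suitable vertex of the outer face from $Y$ to $R$. Let $R=\{s,t\}$. If $D$ had a cut vertex $v$, then $v\in Y$, and a component $Y'$ of $D-v$ disjoint from $R$ would give a smaller patch $(Y',\{v\})$. So $D$ is 2-connected, and its outer face is bounded by a cycle $C$ through the edge $st$. This cycle has no chord. Indeed, the vertices strictly on the side of a chord $pq$ away from the edge $st$ would form a smaller patch with $\{p,q\}$.

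Let $I=V(D)-V(C)$. Each vertex of $C$ other than $s,t$ has a neighbor in $I$, so $I$ is a nonempty proper subset of $Y$. All neighbors in $G$ of vertices of $I$ belong to $D$. Since $(I,\emptyset)$ is not a patch, some vertex of $I$ has at least three neighbors on $C$.

Choose $z\in I$ and a subpath $Q$ of $C$ that avoids the edge $st$ and contains three neighbors of $z$, with $Q$ as short as possible. Then $z$ has exactly three neighbors $y_1,y_2,y_3$ on $Q$, where $y_1,y_3$ are the ends of $Q$. Let $Y'$ be the set of vertices strictly inside the cycle formed by $Q$ and $y_1zy_3$. Because of the edge $zy_2$, the neighbors on $C$ of any one vertex of $Y'$ lie on a proper subpath of $Q$. By the choice of $Q$, there are at most two of them. So if $Y'\ne\emptyset$, then $(Y',\{z\})$ is a smaller patch.

Hence $Y'=\emptyset$. Each internal vertex of $Q$ has a neighbor in $I$, and this neighbor can only be $z$. Therefore $Q=y_1y_2y_3$, and $G[\{z,y_1,y_2,y_3\}]$ contains $K_4^-$. \qed

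\section{Concluding remarks}

We have determined the largest list chromatic number of a graph with no $TK_5$, and shown that the largest chromatic number is 4 or 5. We have not proved Haj\'os' conjecture that it is 4. There are two obstacles to doing so by the present method. First, a patch need not be reducible when only four colors are available. Second, if vertices of degree 4 are allowed, then a vertex of degree 3 in $K$ need not be heavy, and Lemma~\ref{center} may not apply. This second obstacle is real: $K_{4,4}$ is 4-connected and nonplanar, but contains neither $TK_5$ nor $K_4^-$. The same graph shows that the degree bound in Theorem~\ref{mader} cannot be lowered.

Our proof uses 4-connectivity together with minimum degree 5, and never 5-connectivity. This suggests the following strengthening of the Kelmans-Seymour conjecture.

\begin{ques}
Does every $4$-connected nonplanar graph of minimum degree at least $5$ contain $TK_5$?
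\end{ques}

By Theorem~\ref{main}, it is enough to consider graphs that have a patch.

Mader \cite{Ma98} also asked whether more than $12(n-2)/5$ edges force $K_4^-$, $K_{2,3}$ or $TK_5$ in a graph with $n\ge 4$ vertices. Theorem~\ref{mader} answers this for graphs of minimum degree at least 5. The general case involves vertices of degree 3 and 4, and is not settled here.

\begin{thebibliography}{99}

\bibitem{Ca79} P. A. Catlin, Haj\'os' graph-coloring conjecture: variations and counterexamples, {\it J. Combin. Theory Ser. B} {\bf 26} (1979) 268--274.

\bibitem{Di52} G. A. Dirac, A property of 4-chromatic graphs and some remarks on critical graphs, {\it J. London Math. Soc.} {\bf 27} (1952) 85--92.

\bibitem{Di22} A. A. Diwan, Subdivisions of maximal 3-degenerate graphs of order $d+1$ in graphs of minimum degree $d$, arXiv:2004.08528.

\bibitem{D4CT} A. Gir\~ao, F. Illingworth, B. Mohar, S. Norin, R. Steiner, Y. Tamitegama, J. Tan, D. R. Wood and J. H. Yip, The dominating 4-colour theorem, arXiv:2605.10112.

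\bibitem{HWY} D. He, Y. Wang and X. Yu, The Kelmans-Seymour conjecture I--IV, {\it J. Combin. Theory Ser. B} {\bf 144} (2020); arXiv:1511.05020, 1602.07557, 1609.05747, 1612.07189.

\bibitem{MY10} J. Ma and X. Yu, Independent paths and $K_5$-subdivisions, {\it J. Combin. Theory Ser. B} {\bf 100} (2010) 600--616.

\bibitem{MY13} J. Ma and X. Yu, $K_5$-subdivisions in graphs containing $K_4^-$, {\it J. Combin. Theory Ser. B} {\bf 103} (2013) 713--732.

\bibitem{Ma73} W. Mader, Grad und lokaler Zusammenhang in endlichen Graphen, {\it Math. Ann.} {\bf 205} (1973) 9--11.

\bibitem{Ma98} W. Mader, $3n-5$ edges do force a subdivision of $K_5$, {\it Combinatorica} {\bf 18} (1998) 569--595.

\bibitem{NI92} H. Nagamochi and T. Ibaraki, A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph, {\it Algorithmica} {\bf 7} (1992) 583--596.

\bibitem{Sk98} R. \v{S}krekovski, Choosability of $K_5$-minor-free graphs, {\it Discrete Math.} {\bf 190} (1998) 223--226.

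\bibitem{SY16} Y. Sun and X. Yu, On a coloring conjecture of Haj\'os, {\it Graphs Combin.} {\bf 32} (2016) 351--361.

\bibitem{Th94} C. Thomassen, Every planar graph is 5-choosable, {\it J. Combin. Theory Ser. B} {\bf 62} (1994) 180--181.

\bibitem{Th05} C. Thomassen, Some remarks on Haj\'os' conjecture, {\it J. Combin. Theory Ser. B} {\bf 93} (2005) 95--105.

\bibitem{Vo93} M. Voigt, List colourings of planar graphs, {\it Discrete Math.} {\bf 120} (1993) 215--219.

\bibitem{Wa37} K. Wagner, \"Uber eine Eigenschaft der ebenen Komplexe, {\it Math. Ann.} {\bf 114} (1937) 570--590.

\bibitem{Wh32} H. Whitney, Congruent graphs and the connectivity of graphs, {\it Amer. J. Math.} {\bf 54} (1932) 150--168.

\bibitem{WL10} D. R. Wood and S. Linusson, Thomassen's choosability argument revisited, {\it SIAM J. Discrete Math.} {\bf 24} (2010) 1632--1637.

\bibitem{XXYY} Q. Xie, S. Xie, X. Yu and X. Yuan, 4-separations in Haj\'os graphs, {\it J. Graph Theory} {\bf 99} (2022) 485--508.

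\bibitem{YZ06} X. Yu and F. Zickfeld, Reducing Haj\'os' 4-coloring conjecture to 4-connected graphs, {\it J. Combin. Theory Ser. B} {\bf 96} (2006) 482--492.

\end{thebibliography}

\end{document}
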